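\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ham}{\operatorname{Ham}}

\begin{document}

\title{Toric embeddings and packing stability beyond ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every compact connected symplectic four-manifold is fully filled by $N$ equal copies of $D$, for all large $N$, whenever $D$ is a smooth dynamically convex toric domain or is $C^\infty$ close to an ellipsoid. The proof rests on a volume filling embedding theorem for thin toric domains which requires no concavity. Packing stability thus holds on an open set of shapes, including convex domains with no symmetry. On another open set of shapes it fails.
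\end{abstract}

\section{Introduction}

This paper concerns volume filling symplectic embeddings in dimension four. For an open symplectic manifold $U$ we write $U\hookrightarrow V$ if every compact subset of $U$ has a neighborhood which embeds symplectically in the interior of $V$. If the volumes also agree, then $U$ {\it fully fills} $V$. We write $\lambda U$ for $U$ with its form multiplied by $\lambda$. On $\CC^2$ we use the coordinates $\rho_j=\pi|z_j|^2$ and $\theta_j\in\RR/\ZZ$, so that $\omega_0=\sum d\rho_j\wedge d\theta_j$.

A {\it profile} is a nonzero, nonincreasing, right continuous function $H:[0,\infty)\to[0,\infty)$ with bounded support. It defines a toric domain
\[X_H=\{\rho_1<H(\rho_2)\}\subset\CC^2\]
of volume $\int H$. The profile $\Delta_a(\rho)=\max(a-\rho,0)$ gives the open ball $B(a)$, and its multiples give ellipsoids. A profile with support $[0,w]$ is {\it steep} if $H-c\Delta_w$ is nonincreasing for some $c>0$. Equivalently, $X_H=\{\rho_2<f(\rho_1)\}$ for a Lipschitz profile $f$.

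In particular $H$ is steep if it is smooth on $[0,w]$ with $H'<0$ there. If also $H(w)=0$ we call $X_H$ {\it strictly monotone}. These are exactly the smooth dynamically convex toric domains \cite[Proposition 1.8]{GHR}.

The main embedding result says that a steep domain, once stretched far enough, meets no obstruction other than volume.

\begin{theorem}\label{main}
Let $H$ be a steep profile and let $M$ be a compact connected symplectic four-manifold, possibly with smooth boundary. There is a $T_0$ such that, for all $T\ge T_0$, the domain $X_{TH}$ fully fills the multiple of $M$ which has the same volume.
\end{theorem}

For ellipsoids and closed rational $M$ this is a theorem of Buse and Hind \cite{BH2}, who proved it in every dimension. Edtmair \cite{Ed} extended it to all the four-dimensional targets above. Concave toric domains, that is, those with convex $H$, can be reached through Cristofaro-Gardiner's theorem \cite{CG}, which reduces their embeddings to ball packings. No such reduction is available for convex domains, and to our knowledge Theorem \ref{main} is new for them even when $M$ is a ball.

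We turn to packings. For a domain $D\subset\CC^2$, let $p_N^D(M)$ be the supremum of the fraction of the volume of $M$ covered by $N$ disjoint symplectic images of $\lambda D$, as $\lambda$ varies. Following \cite{BH2}, we say that $M$ has {\it packing stability with respect to} $D$ if $p^D_N(M)=1$ for all large $N$.

For balls this was discovered by Biran \cite{Bi1} and extended in \cite{BH1,BH2,BHO,Ed}. Buse and Hind also treated ellipsoids, and raised the question of other shapes. Entov and Verbitsky \cite{EV} then filled linear tori by polydisks, while \cite{CMM} shows that stability can fail for certain generalized convex toric domains. Our next two theorems hold for every target.

\begin{theorem}\label{stable}
Every compact connected symplectic four-manifold has packing stability with respect to $X_H$, for every steep profile $H$.
\end{theorem}

The torus symmetry turns out to be inessential. A strictly monotone domain has two distinguished closed characteristics, where its boundary meets the coordinate axes.

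\begin{theorem}\label{open}
Let $X$ be a ball, an ellipsoid, or any strictly monotone toric domain for which one of the two axis orbits is nondegenerate. Then $X$ has a $C^\infty$ neighborhood $\mathcal U$ such that every compact connected symplectic four-manifold has packing stability with respect to every $D\in\mathcal U$.
\end{theorem}

Nothing is assumed about the dynamics on $\partial D$, which may be chaotic. Some condition on $D$ is necessary, as one sees from the examples of \cite{ABHS}.

\begin{proposition}\label{fail}
For each $\varepsilon>0$ there is a nonempty open set of smooth star-shaped domains $D$ with $p_N^D(B(1))<\varepsilon$ for all $N$.
\end{proposition}

The proofs start from the decomposition of a manifold along a polarizing curve, due to Biran \cite{Bi2}, in the nodal form developed by Opshtein \cite{Op}. Each node contributes a cube. The new step is to divide this cube between the two branches along an arbitrary monotone curve. One branch can then carry a prescribed piece of the boundary of $X_H$, while the other receives only a small error. A fixed point argument removes the errors exactly. For Theorem \ref{open} we also borrow two ideas from Edtmair \cite{Ed}, who applied them to the target: domains are treated as subgraphs of Hamiltonians, and their return maps are factored into half rotations.

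{\bf Outline of the paper.}

Section 2 constructs volume filling embeddings from nodal curves. Section 3 deduces Theorems \ref{main} and \ref{stable}, and Section 4 proves Theorem \ref{open}. Section 5 contains examples and the proof of Proposition \ref{fail}.

\section{Toric embeddings in dimension four}

\subsection{Circle actions and their slices}

By an {\it $S^1$-space} we mean a symplectic four-manifold $V$ with an action of $\RR/\ZZ$ generated by a function $\rho\ge0$. The action must be free on $\{\rho>0\}$. Near $\{\rho=0\}$ it must be locally the rotation of the second factor of $\RR^2\times\CC$, with $\rho=\pi|z|^2$. The {\it slice} $V_c$ is the reduced surface at level $c$.

Rotation of $z_2$ makes $X_H$ an $S^1$-space whose slices are disks of area $H(c)$. We also need a version with boundary. Fix a smooth function $\chi\ge 0$ of integral one which is positive exactly on an open interval. The {\it finger} with profile $H$ is
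\[S(H)=\{(x,t,z)\in\RR^2\times\CC \mid 0\le x<\chi(t)H(\pi|z|^2)\},\]
with the form $dx\wedge dt+\omega_0$. Its boundary is $\{x=0\}$, and its slices are half disks of area $H(c)$. An embedding between subsets of fingers is {\it relative} if it is the identity near the boundary and maps $\{x>0\}$ into itself.

The following lemma is a variant of the suspension argument in \cite{BH1} and of the uniqueness theory in \cite{KT}.

\begin{lemma}\label{slices}
Let $V$ be an $S^1$-space such that $V_c$ is connected and has area at least $H(c)$ whenever $H(c)>0$. Then $X_H\hookrightarrow V$ by equivariant embeddings. Suppose moreover that $V$ is an open subset of a finger, contains $\partial S(H)$, and carries the standard action near its boundary. Then $S(H)\hookrightarrow V$ by relative embeddings.
\end{lemma}

\begin{proof}
A compact subset of $X_H$ lies in the interior of a set
\[Z=\{(\zeta,z)\mid \pi|z|^2\le w,\ \zeta\in D_{\pi|z|^2}\},\]
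where $D_c$ is a smooth family of closed disks with areas less than $H(c)$. By Moser's theorem, the area preserving embeddings $D_c\to V_c$ form a nonempty path connected space. An embedding at one level, or a compact path of them, extends smoothly to nearby levels. So we can cover $[0,w]$ by finitely many intervals carrying smooth families of embeddings, and join consecutive families along such a path over a short part of their overlap.

Lift the resulting family to an equivariant embedding $\Psi:Z\to V$ which preserves $\rho$. The closed form $\Psi^*\omega-\omega_0$ is basic and vanishes on the slices. It therefore equals $d\rho\wedge dh$ for a function $h(\zeta,\rho)$. Precomposing $\Psi$ with $(\zeta,z)\mapsto(\zeta,e^{-2\pi ih}z)$ makes it symplectic.

For fingers, use half disks and embeddings which equal the inclusion near the boundary arc. These again form a nonempty connected space, and $h$ can be taken to vanish near the arc.
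\end{proof}

\subsection{A volume filling embedding from a nodal curve}

Fix $d\ge3$ and put $g=(d-1)(d-2)/2$. Let $q>0$, and let $\varphi_1,\dots,\varphi_g:[0,q]\to[0,q]$ be continuous nondecreasing functions with $\varphi_i(q)=q$. For such a function set
\[u_\varphi(c)=\operatorname{length}\{x\in[0,q]\mid \varphi(x)>c\}.\]
The {\it nodal profile} defined by these data vanishes for $c\ge q$, and for $c<q$ is
\begin{equation}\label{nodal}
G(c)=(3d-2)(q-c)+\sum_{i=1}^g\big(u_{\varphi_i}(c)+q-\varphi_i(c)\big).
\end{equation}
We call $q$ its {\it width} and $qd$ its {\it size}. Since $\int u_\varphi=\int\varphi$, we have $\int G=(qd)^2/2$, which is the volume of $B(qd)$.

\begin{proposition}\label{ball}
There is an open set $V\subset B(qd)$ with a circle action making it an $S^1$-space, with $\rho<q$, such that:
\begin{enumerate}
\item[(i)] for $0\le c<q$ the slice $V_c$ is connected and has area $G(c)$;
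\item[(ii)] near the set $\Gamma=\{\rho_1+\rho_2=qd,\ \rho_2<q\}$, the set $V$ coincides with $B(qd)$ and $\rho=\rho_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling we may take $q=1$. Let $S=\partial B(d)$.

{\it The curve.} A generic rational plane curve of degree $d$ has $g$ nodes and is transverse to the line at infinity. After a complex linear change of coordinates, one of its asymptotic directions is the $z_1$ axis and the others lie in $\{\rho_2>2\rho_1\}$. Shrink the curve towards the origin and cut it off. This gives a nodal symplectic curve $\Sigma$ which, outside $B(1)$, is a union of $d$ complex lines through the origin. After a small isotopy \cite[Lemma 2.3]{Go}, each node has a Darboux chart in which $\Sigma$ is the union of the axes.

Let $\Sigma^*$ be $\Sigma\cap\overline{B(d)}$ with its nodes removed. It is connected and has $2g$ punctures. By Stokes' theorem its area is $d^2$.

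{\it The Liouville form.} Choose a primitive $\lambda_0$ of $\omega_0$ which equals $\sum\rho_jd\theta_j$ near $S$, and also near each node in its chart. Choose $\vartheta:\CC^2\setminus\Sigma\to\RR/\ZZ$ of degree one on the meridians of $\Sigma$. We are free to add real functions to $\vartheta$, and arrange the following.
\begin{enumerate}
\item[(a)] Near each node, $\vartheta=\theta_1+\theta_2$.
\item[(b)] Near $S$, the form $d\vartheta$ takes the value $d$ on $\partial_{\theta_1}+\partial_{\theta_2}$.
\item[(c)] Near the intersection of $S$ with each line, $\vartheta=(d-1)\theta_1+\theta_2$ in unitary coordinates for which the line is $\{z_2=0\}$. For the $z_1$ axis this holds in the standard coordinates, near all of $S\cap\{\rho_2<\rho_1\}$.
\end{enumerate}
For (b) and (c), start from the argument of the product of the $d$ linear forms and add a function pulled back from $\CC P^1$. Put $\lambda=\lambda_0-d\vartheta$. By (b), the derivative of $\rho_1+\rho_2$ along the Liouville field of $\lambda$ is $\rho_1+\rho_2-d$. Hence this field is tangent to $S$.

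{\it The model.} Let $\beta=\lambda_0|_{\Sigma^*}$. Let $E$ be the product of $\Sigma^*$ with an open disk of area one, with polar coordinates $(\rho,\phi)$ on the disk, and set
\[\lambda_E=(1-\rho)(\beta-d\phi).\]
Then $d\lambda_E$ extends to a symplectic form on $E$. The Liouville field is $-(1-\rho)\partial_\rho$.

Near a puncture write $\beta=r\,d\theta_1$. The substitution
\begin{equation}\label{sub}
\rho_2=\rho,\qquad \rho_1=1-(1-\rho)(1-r),\qquad \phi=\theta_1+\theta_2
\end{equation}
turns $\lambda_E$ into $(\rho_1-1)d\theta_1+(\rho_2-1)d\theta_2$, which is $\lambda$ near the node. Near a boundary circle we again have $\beta=r\,d\theta_1$. There the substitution $\rho_2=\rho$, $\rho_1=d-1+(1-\rho)(r-d+1)$, $\phi=\vartheta$ turns $\lambda_E$ into $\lambda$.

By the symplectic neighborhood theorem, these local identifications extend to a neighborhood of $\Sigma^*$, with the normal framing given by $\vartheta$. We may then take $\vartheta=\phi$ on this neighborhood. The smooth closed form $\lambda_0-(1-\rho)\beta-\rho\,d\phi$ vanishes on $\Sigma^*$, and vanishes identically near the nodes and near $S$. It is thus the differential of a function which is zero on $\Sigma^*$. Cutting off this function and changing $\lambda_0$ by its differential, we obtain $\lambda=\lambda_E$ near $\Sigma^*$.

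Since $d^2-2g=3d-2>0$, we can choose disjoint closed disks of area one in the interior of $\Sigma^*$, one around each puncture. Extend the coordinates $(r,\theta_1)$ over them, and change $\phi$ over each disk by a function on the base so that $\beta=r\,d\theta_1$ throughout the disk. Formula (\ref{sub}) then identifies the parts of $E$ over the two open disks at a node with the halves $\{\rho_2<\rho_1\}$ and $\{\rho_1<\rho_2\}$ of the cube
\[C=\{\rho_1<1,\ \rho_2<1\}.\]
Glue in one cube for each node, and call the result $\widehat E$. In each cube the Liouville field is radial from the point $(1,1)$ of the moment plane.

{\it The embedding.} We have identified a neighborhood of $\Sigma$ in $\overline{B(d)}$ with a neighborhood of the core of $\widehat E$, preserving Liouville forms. The latter neighborhood can be taken invariant under the forward flow, and every point of $\widehat E$ flows into it. The backward flow of $\lambda$ on $\overline{B(d)}\setminus\Sigma$ is complete, because it preserves $S$ and moves away from $\Sigma$.

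We therefore extend the identification to $\widehat E$ by flowing forward in $\widehat E$ and then backward, for the same time, in the ball. The extension is symplectic. It is injective, since two points with the same image lie on one trajectory, whose final part is in the given neighborhood. It sends the interior of $\widehat E$ into $B(d)$.

By (c), over a short collar of the boundary circle on the $z_1$ axis, the extension is given by the substitution above. The image of this part is the toric region over a triangle with vertices $(d,0)$, $(d-1,1)$ and $(d-\eta,0)$. This is a neighborhood of $\Gamma$ in $\overline{B(d)}$.

{\it The circle action.} Remove from the interior of $\widehat E$ the closure of the hypersurface $\{\rho_2=\varphi_i(\rho_1)\}$ in the $i$th cube, for each $i$, and call the result $V$. Away from the cubes, rotate the fibers of $E$. In the $i$th cube, rotate $z_2$ on $\{\rho_2<\varphi_i(\rho_1)\}$ and rotate $z_1$ on $\{\rho_2>\varphi_i(\rho_1)\}$. These actions agree where the pieces meet, along the faces $\rho_1=1$ and $\rho_2=1$, and (ii) holds.

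The slice $V_c$ contains the complement of the $2g$ disks in $\Sigma^*$, which is connected and now has area $(3d-2)(1-c)$. The $i$th cube adds two annuli or disks, of areas $u_{\varphi_i}(c)$ and $1-\varphi_i(c)$. Each of them, if nonempty, is attached along the boundary of the corresponding disk. This proves (i).
\end{proof}

Property (ii) lets us use several balls at once.

\begin{corollary}\label{sum}
Let $G$ be a finite sum of nodal profiles with sizes $L_i$, and let $P=\sum\Delta_{L_i}$. Then $X_G$ fully fills $X_P$, and $S(G)\hookrightarrow S(P)$ by relative embeddings.
\end{corollary}

\begin{proof}
Let $W$ be $X_P$ or $S(P)$, and fix $\mu<1$. Use Lemma \ref{slices} to embed the closed balls of capacities $\mu L_i$ equivariantly in the interior of $W$, each in the complement of the earlier ones. This is possible because removing a closed disk from a slice leaves it connected.

In each ball apply Proposition \ref{ball}, scaled by $\mu$. Let $W'$ be the union of the complement of the closed balls, the sets $V$, and the sets $\Gamma$. By (ii), $W'$ is open and the circle actions on these pieces fit together. The slices of $W'$ are connected and have areas at least $\mu G(c/\mu)$. Now apply Lemma \ref{slices} to $W'$ and let $\mu\to1$.
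\end{proof}

\section{Volume filling embeddings}

The next proposition is an exact identity, which is why no volume is lost.

\begin{proposition}\label{decomp}
Let $H$ be steep with support $[0,w]$. There are $T_0$ and $L$ such that, for every $T\ge T_0$, the profile $TH$ is a finite sum of nodal profiles whose sizes lie in $(w,L]$.
\end{proposition}

\begin{proof}
We may assume that $w=1$ and that $H-c\Delta_1$ is nonincreasing. The plan is to cut $TH$ into thin layers and let the terms $u_\varphi$ in (\ref{nodal}) account for them. The other terms add up to a small Lipschitz function, which we subtract in advance.

{\it Constants.} For small $\varepsilon>0$ put
\[J=\lceil\varepsilon^{-3/2}\rceil,\qquad \kappa=2H(0)\sqrt\varepsilon,\qquad \eta=H(0)-H(\kappa).\]
Then $\eta>0$, and $\eta\to0$ as $\varepsilon\to0$ by right continuity. Fix $\varepsilon$ so small that
\[\varepsilon<c/2,\qquad \kappa\le1/2,\qquad 2J\varepsilon^2/c+12\eta\le c/4.\]
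In particular $3\eta\le c$. Next fix $d$ so large that, with $\nu=(3d-2)/g$,
\[(J\varepsilon+3\eta)\nu\le c/4,\qquad d\,(1-2\varepsilon/c)^J>1.\]
For large $T$ we can choose multiples $n$ and $n_*$ of $g$ with
\[\varepsilon T/2\le n\le\varepsilon T,\qquad 2\eta T\le n_*\le3\eta T.\]

Let $\mathcal B$ be the set of nonincreasing functions on $[0,\infty)$ which vanish on $[1,\infty)$ and have Lipschitz constant at most $cT/2$. It is convex, and compact in the uniform norm.

{\it Layers.} Given $b\in\mathcal B$, let $Q=TH-b$. Then $Q-(cT/2)\Delta_1$ is nonincreasing. Hence the inverse
\[f(h)=\operatorname{length}\{\rho\mid Q(\rho)>h\}\]
is Lipschitz with constant $2/(cT)$, and it depends continuously on $b$. Also $f(0)=1$, and $f(h)>\rho$ if and only if $Q(\rho)>h$. Define
\[h_0=0,\qquad q_j=f(h_j),\qquad h_{j+1}=h_j+nq_j .\]
Then $q_j\ge q_{j+1}\ge(1-2\varepsilon/c)q_j>0$. In particular $h_J<Q(0)\le TH(0)$. Since $h_J\ge Jnq_J$, we get $q_J\le\kappa$.

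For $0\le j<J$, define $\varphi_j:[0,q_j]\to[0,q_j]$ by
\[\varphi_j(x)=f\big(h_j+n(q_j-x)\big).\]
It is nondecreasing, with $\varphi_j(q_j)=q_j$ and Lipschitz constant at most $2\varepsilon/c$. By construction
\begin{equation}\label{layer}
n\,u_{\varphi_j}=\min(Q,h_{j+1})-\min(Q,h_j).
\end{equation}

It remains to treat the part of $Q$ above $h_J$. Put $y=(Q(0)-h_J)/n_*$. We have
\[0<Q(0)-h_J\le Q(0)-Q(q_J)\le\eta T,\]
so $0<y\le1/2$. Define $\varphi_*:[0,1]\to[0,1]$ by $\varphi_*(x)=f(Q(0)-n_*x)$ on $[0,y]$, and continue it linearly from $(y,q_J)$ to $(1,1)$. Its Lipschitz constant is at most $2$, and
\begin{equation}\label{top}
n_*u_{\varphi_*}=\max(Q-h_J,0)+n_*\ell,\qquad
\ell=(1-y)\min\Big(1,\frac{\Delta_1}{1-q_J}\Big).
\end{equation}
The function $\ell$ also has Lipschitz constant at most $2$.

{\it The fixed point.} For each $j<J$, take $n/g$ copies of the nodal profile of width $q_j$ whose $g$ functions all equal $\varphi_j$. Take also $n_*/g$ copies of the nodal profile of width $1$ defined in the same way by $\varphi_*$. By (\ref{nodal}), (\ref{layer}) and (\ref{top}), their sum is $Q+b'$, where
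\[b'=n\sum_{j<J}\big((q_j-\varphi_j)+\nu\Delta_{q_j}\big)+n_*\big(\ell+(1-\varphi_*)+\nu\Delta_1\big).\]
Here each term is extended by zero beyond its width. All terms are continuous and nonincreasing, and the Lipschitz constant of $b'$ is at most
\[J\varepsilon T(2\varepsilon/c+\nu)+3\eta T(4+\nu)\le cT/2.\]
So $b\mapsto b'$ is a continuous map of $\mathcal B$ to itself. By Schauder's theorem it has a fixed point, and for that $b$ the sum is $Q+b=TH$. All the sizes lie in $(1,d]$.
\end{proof}

To pass from $X_P$ to a general target we use three known results. Write $c_k$ for the ECH capacities \cite{Hu1}.
\begin{enumerate}
\item[(A)] Every compact connected symplectic four-manifold, possibly with smooth boundary, is fully filled by some ellipsoid \cite[Theorem B]{Ed}. For closed rational manifolds this is already in \cite{BH2,Op}.
\item[(B)] If $X$ is a concave toric domain, $X'$ is a convex toric domain, and $c_k(X)\le c_k(X')$ for all $k$, then the interior of $X$ embeds symplectically in the interior of $X'$ \cite[Theorem 1.2]{CG}.
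\item[(C)] A concave toric domain with weights $L_i$ has $k$th capacity equal to the maximum of $\sum L_id_i$ over integers $d_i\ge0$ with $\sum(d_i^2+d_i)\le2k$ \cite[Theorem 1.4]{CCFHR}.
\end{enumerate}

\begin{lemma}\label{target}
Given $M$ and $L$, there is a $v_0$ with the following property. If $G$ is a finite sum of nodal profiles of size at most $L$ and $\int G\ge v_0$, then $X_G$ fully fills a multiple of $M$.
\end{lemma}

\begin{proof}
Put $v=\int G$. By (A), the multiple of $M$ of volume $v$ is fully filled by an ellipsoid $E(a,b)$, where $a\le b$, $ab=2v$, and $b/a$ depends only on $M$. By Corollary \ref{sum} it is enough to show that $X_P\hookrightarrow E(a,b)$, where $P=\sum\Delta_{L_i}$.

The domain $X_P$ is concave, with weights $L_i$. Let $x=c_k(X_P)=\sum L_id_i$ as in (C). By the Cauchy--Schwarz inequality,
\[x^2\le2v\sum d_i^2\le2v(2k-x/L),\qquad\text{so}\qquad x^2+(2v/L)x\le4vk.\]
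Let $y=c_k(E(a,b))$, where $k\ge1$, so that $y\ge a$. There are more than $k$ pairs of nonnegative integers $(i,j)$ with $ai+bj\le y$, and their number is at most $(y+a+b)^2/(2ab)$. Therefore
\[4vk\le y^2+\big(2(a+b)+(a+b)^2/a\big)y.\]
The coefficient of $y$ is a fixed multiple of $\sqrt v$, so it is at most $2v/L$ when $v$ is large. Then $x\le y$ for all $k$, and (B) applies.
\end{proof}

{\it Proof of Theorem \ref{main}.} Combine Proposition \ref{decomp} with Lemma \ref{target}. \qed

\medskip

{\it Proof of Theorem \ref{stable}.} For any profiles $H_1,\dots,H_N$ we have
\begin{equation}\label{merge}
X_{H_1}\sqcup\dots\sqcup X_{H_N}\hookrightarrow X_{H_1+\dots+H_N}.
\end{equation}
Indeed, the target contains the disjoint invariant open sets
\[\Big\{0<\theta_1-\textstyle\sum_{j<i}\frac{H_j}{H_1+\dots+H_N}<\frac{H_i}{H_1+\dots+H_N}\Big\},\]
with the profiles evaluated at $\rho_2$, whenever the profiles are continuous. Their slices are sectors of area $H_i(c)$, so Lemma \ref{slices} applies. When all $H_i$ equal $H$ these sets are the sectors $(i-1)/N<\theta_1<i/N$, and continuity is not needed. These are the only two cases we shall use. Thus $N$ copies of $X_H$ fully fill $X_{NH}$, and Theorem \ref{main} finishes the proof. \qed

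\section{Full filling by perturbed domains}

We will show that a bounded number of copies of a perturbed domain fully fill a steep toric domain.

Let $\DD=\{\rho<1\}\subset\CC$, and let $\sigma$ be its rotation through the angle $\pi$. Hamiltonian flows are defined by $\iota_X\omega_0=dK$. The flow of a radial function $G(\rho)$ is written $R_G^t$.

Apply Proposition \ref{decomp} and Corollary \ref{sum} to $\Delta_1$. We obtain a number $\tau\in\frac12+\ZZ$ and a profile $P=\sum\Delta_{L_i}$, with every $L_i>1$, such that
\begin{equation}\label{half}
S(\tau\Delta_1)\hookrightarrow S(P)\ \text{ by relative embeddings},\qquad \textstyle\int P=\tau/2.
\end{equation}
These are fixed from now on. On $\DD$ the time one map of $\tau\Delta_1$ is $\sigma$, whereas that of $P$ is the identity. Let $F=\{\rho\le\max L_i\}$.

\subsection{Subgraphs}

For a continuous function $K\ge0$ on $\RR/\ZZ\times F$, let $X_K$ be the interior of $\{z_2\in F,\ \rho_1<K(\theta_1,z_2)\}$. Write $K\preceq K'$ if $X_{K+\varepsilon}\hookrightarrow X_{K'+\varepsilon'}$ whenever $0<\varepsilon<\varepsilon'$. This relation is transitive and is closed under uniform limits.

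Call $K\ge0$ {\it admissible} if it is smooth and, outside a compact subset of $\DD$, depends only on $t$ and $\rho$. Put $K^{(j)}(t,z)=jK(jt,z)$. Part (i) of the next lemma is the subgraph principle used in \cite{Ed}.

\begin{lemma}\label{moves}
(i) Let $K^u$, $u\in[0,1]$, be a smooth family of admissible functions. Suppose that their time one maps, and their time averages near $\partial F$, do not depend on $u$. Then $K^0\preceq K^1$.

(ii) Let $K=\sum\chi_i(t)K_i(z)$, where the $\chi_i$ are bump functions of integral one with disjoint supports and $K_i\ge0$. Suppose that one $K_i$ equals $\tau\Delta_1\circ\rho\circ a^{-1}$ with $a\in\Ham_c(\DD)$. If $K'$ is obtained by replacing this term by $P\circ\rho\circ a^{-1}$, then $K\preceq K'$.

(iii) If $K$ is a uniform limit of admissible functions and $\varepsilon>0$, then the disjoint union of $j$ copies of $X_K$ satisfies $\sqcup_jX_K\hookrightarrow X_{K^{(j)}+\varepsilon}$.
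\end{lemma}

\begin{proof}
(i) Let $\phi^u_t$ be the flow of $K^u$. The map
\[\Psi^u(s,t,z)=\big(s+K^u(t,\phi^u_tz),\,t,\,\phi^u_tz\big)\]
preserves $ds\wedge dt+\omega_0$. Since $\phi_1^u$ is independent of $u$, the maps $\Psi^u\circ(\Psi^0)^{-1}$ descend to a symplectic isotopy of $\RR\times\RR/\ZZ\times F$. It carries the graph of $K^0+\varepsilon$ to that of $K^u+\varepsilon$. It is Hamiltonian by the condition on time averages, and its generating functions are radial near $\partial F$. Multiply them by a function of $s$ which vanishes near $s=0$ and equals one for $s\ge\varepsilon/2$. The new flow carries $X_{K^0+\varepsilon}$ to $X_{K^u+\varepsilon}$.

(ii) After applying $a^{-1}$ to $z_2$, the part of $X_{K+\varepsilon}$ where $\rho_1\ge\varepsilon$ and $\chi_i(\theta_1)>0$ is the finger $S(\tau\Delta_1)$. Use (\ref{half}) on this finger and the identity elsewhere.

(iii) We may assume that $K$ is admissible. By (i) we may also reparametrize time so that $K$ vanishes for $t$ outside a compact interval $I\subset(0,1)$. Then $X_{K+\delta}$ consists of the part $\rho_1<\delta$ and a part where $\theta_1\in I$. For $i=0,\dots,j-1$, map the second part by
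\[(\rho_1,\theta_1)\mapsto\big(j(\rho_1-\delta)+\varepsilon,\ (\theta_1+i)/j\big).\]
If $j\delta<\varepsilon$, this map of the $z_1$ plane extends symplectically over $\{\rho_1<\delta\}$, with values in $\{\rho_1<\varepsilon,\ i/j<\theta_1<(i+1)/j\}$. The $j$ images are disjoint and lie in $X_{K^{(j)}+\varepsilon}$.
\end{proof}

Below, paths are reparametrized to be stationary near $t=0,1$, so that their Hamiltonians are periodic. By (i) the choice of parametrization does not matter. Part (i) also allows us to replace a pointwise composition $\phi_t\psi_t$ of admissible paths by their concatenation. Indeed, the paths $\phi_{\alpha(t)}\psi_{\beta(t)}$ with $\alpha,\beta$ nondecreasing all have nonnegative Hamiltonians.

\subsection{Factorization into half rotations}

Put $y=-\log_2(1-\rho)$, and let $U_i=\{|y-i|<0.9\}\subset\DD$ for $i\ge0$. The set $U_0$ is a disk and the others are annuli. Sets whose indices have the same parity are disjoint.

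For $i\ge1$, multiplying $1-\rho$ by $2^{i-1}$ identifies $U_i$ with $U_1$. This map commutes with $\sigma$ and multiplies area, and hence Hamiltonians, by $2^{i-1}$. A function $k$ on $[0,1]\times\DD$ will be called {\it small} if its restriction to $U_0$ and all its rescaled restrictions to the $U_i$ are $C^\infty$ close to zero, uniformly in $i$. If $k$ is sufficiently small, then its flow $\psi_t$ satisfies
\begin{equation}\label{small}
|k|\le\Delta_1,\qquad \Delta_1\circ\psi_t^{\pm1}\le2\Delta_1 .
\end{equation}
Here and below a profile is regarded as a function on $F$ through $\rho$.

\begin{lemma}\label{factor}
There is an even integer $m$ such that the time one map of every sufficiently small $k$ with compact support in $\DD$ has the form
\[R_b^1\circ\prod_{l=1}^m a_l\sigma a_l^{-1}.\]
Here $a_l\in\Ham_c(\DD)$, and $b$ is a radial function with compact support in $\DD$ such that $|b'|\le1$ and $\int_\DD b=\int_0^1\!\int_\DD k$. Neither $m$ nor the required smallness depends on the support of $k$.
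\end{lemma}

\begin{proof}
First let $U$ be $U_0$ or $U_1$. The kernel of the Calabi homomorphism on $\Ham_c(U)$ is simple \cite{Ba}. The products of an even number of conjugates $a\sigma a^{-1}$, with $a\in\Ham_c(U)$, form a nontrivial normal subgroup of this kernel. So they form the whole kernel.

Let $\mathcal G$ be the group of elements of the kernel supported in $\{|y-i|\le0.8\}$, where $i=0$ or $1$ respectively. This is a Polish group in the $C^\infty$ topology. Let $A_r\subset\mathcal G$ be the set of products of $2r$ conjugates. These sets are analytic and cover $\mathcal G$, so one of them is not meager. By Pettis' theorem \cite[9.9 and 21.6]{Ke}, the set $A_rA_r^{-1}\subset A_{2r}$ is then a neighborhood of the identity. Thus a fixed number of conjugates suffices near the identity. By rescaling, the same number suffices on every $U_i$.

Now choose a $2$-periodic function $\zeta(y)$ which equals $1$ within $0.3$ of the even integers and $0$ within $0.3$ of the odd integers. Write the flow of $k$ as $\psi'_t\psi''_t$, where $\psi'$ is generated by $\zeta k$ and $\psi''$ by $((1-\zeta)k)\circ\psi'_t$. Then $\psi'$ is a product of small flows supported in $\{|y-i|\le0.8\}$ with $i$ even, and $\psi''$ is a similar product with $i$ odd.

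On each $U_i$, cancel the Calabi invariant with the flow of a multiple of a fixed, rescaled, radial bump function. The slopes of these corrections are uniformly small. Then factor what remains as above. For indices of one parity the supports are disjoint, so the factorizations can be carried out simultaneously with a fixed number of factors. Finally move the radial corrections to the left. They commute with $\sigma$, so this only conjugates the $a_l$.
\end{proof}

\begin{proposition}\label{toricize}
Let $X_H$ be strictly monotone, with $H$ supported on $[0,1]$, and let $j$ be sufficiently large. Let $K=H+k$, where $k$ is a sufficiently small function on $\RR/\ZZ\times\DD$, extended by zero. Then there is a continuous steep profile $H_j$ with $\int H_j=j\vol X_K$ such that $\sqcup_jX_K\hookrightarrow\lambda X_{H_j}$ for all $\lambda>1$.
\end{proposition}

\begin{proof}
Say $H'\le-c$. Fix $j$ with $jc\ge4(m\tau+2)+1$. The smallness of $k$ will depend on $j$.

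Assume first that $k$ has compact support in $\DD$. The corners of $H$, $\Delta_1$ and $P$ lie in $\{\rho\ge1\}$, outside the supports of all the nonradial terms below. We round them off by a common smoothing. Since $\preceq$ is closed under uniform limits, we leave this out of the notation.

The flow of $K^{(j)}$ is $R_{jH}^t\psi_t$, where $\psi_t$ is generated by the small function $jk(jt,R^t_{jH}z)$. Factor $\psi_1$ as in Lemma \ref{factor}, and put
\[\beta_t=\prod_{l=1}^m a_lR^t_{\tau\Delta_1}a_l^{-1},\qquad
G=m\tau\Delta_1-b,\qquad \ell_t=\psi_t^{-1}R_G^{-t}\beta_t .\]
Since $m$ is even, $\ell_t$ is a loop, and it has compact support in $\DD$. The Hamiltonian of $\beta_t$ is nonnegative, and $G\le(m\tau+1)\Delta_1$. So by (\ref{small}) the Hamiltonian $Q$ of $\ell_t$ satisfies
\[Q\ge-2(m\tau+2)\Delta_1 .\]

For $0<u\le1$ consider the rescaled loop $\ell^u_t(z)=u\ell_t(z/u)$. Its Hamiltonian $u^2Q(t,z/u)$ satisfies the same lower bound, and tends uniformly to zero as $u\to0$. By (\ref{small}) and the choice of $j$, the Hamiltonian $K^u$ of the path $R_{jH}^t\psi_t\ell_t^u$ satisfies
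\[K^u\ge\big(jc-1-4(m\tau+2)\big)\Delta_1\ge0 .\]
All these paths have the same endpoint, and $K^u\to K^{(j)}$ uniformly as $u\to0$. Lemma \ref{moves}(i) therefore gives $K^{(j)}\preceq K^1$.

The flow of $K^1$ is $R^t_{jH-G}\beta_t$. It is a composition of the flows of the nonnegative functions $jH-G$ and $\tau\Delta_1\circ a_l^{-1}$. Replace it by the concatenation of these flows. By Lemma \ref{moves}(ii), replace each $\tau\Delta_1\circ a_l^{-1}$ by $P\circ a_l^{-1}$.

Since $R_P^1$ is the identity on $\DD$, the time one map of $P\circ a^{-1}$ is the same for all $a\in\Ham_c(\DD)$. By Lemma \ref{moves}(i) we may thus deform each $a_l$ to the identity. The Hamiltonian is now radial, and the same lemma replaces it by its time average. We conclude that
\begin{equation}\label{final}
K^{(j)}\preceq H_j:=jH-m\tau\Delta_1+b+mP .
\end{equation}

For general $k$, multiply by cutoff functions $\zeta_0(y-r)$, where $\zeta_0$ is fixed and $r\to\infty$. The products are uniformly small and converge uniformly to $k$. A subsequence of the corresponding functions $b$ converges uniformly, as they have Lipschitz constant one. So (\ref{final}) still holds, with a $1$-Lipschitz function $b$ which vanishes for $\rho\ge1$.

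The profile $H_j$ is steep, with support $[0,\max L_i]$. Its integral is $j\vol X_K$, by (\ref{half}) and the formula for $\int b$. For each $\lambda>1$ we have $X_{H_j+\varepsilon}\subset\lambda X_{H_j}$ when $\varepsilon$ is small. The result follows from Lemma \ref{moves}(iii).
\end{proof}

{\it Proof of Theorem \ref{open}.} We first put $D$ in the form $X_K$. Write $X=X_H$ with $H$ supported on $[0,1]$, and suppose that the orbit $\gamma=\{z_1=0,\ \rho_2=1\}$ is nondegenerate. This covers every ellipsoid other than the ball, on taking its shorter orbit. Then $\partial D$ has a closed characteristic $C^\infty$ close to $\gamma$. If $X$ is a ball, $\partial D$ has a closed characteristic $C^\infty$ close to some Hopf circle \cite{Bo}, and a unitary map moves that circle to $\gamma$.

Rescale $D$ so that the characteristic has action one. A $C^\infty$ small Hamiltonian diffeomorphism then takes it to $\gamma$. Near $\gamma$ we now have
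\[\partial D=\{\rho_2=1-p(z_1,\theta_2)\},\]
where $p$ is $C^\infty$ close to the corresponding function for $X$. Since $\gamma$ is a characteristic, $p$ vanishes to second order at $z_1=0$. So $p/\rho_1$ is a positive smooth function of $(|z_1|,\theta_1,\theta_2)$.

Solving for $\rho_1$ gives $\rho_1=H(\rho_2)+k$, where
\[k=(1-\rho_2)\,\tilde k\big(\sqrt{1-\rho_2},\theta_1,\theta_2\big)\]
and $\tilde k$ is $C^\infty$ close to zero. Away from $\gamma$, the boundary is a graph $\rho_1=H+k(\theta_1,z_2)$ with $k$ also $C^\infty$ close to zero. Thus the interior of $D$ is $X_{H+k}$, and $k$ is small in our sense.

Choose $\mathcal U$ so that Proposition \ref{toricize} applies to two consecutive integers $j$ and $j+1$. Every large $N$ can be written as $rj+s(j+1)$ with $r$ and $s$ both as large as we please. By (\ref{merge}), $N$ copies of $D$ then embed in $\lambda X_{rH_j+sH_{j+1}}$ for every $\lambda>1$, and the volumes agree when $\lambda=1$. By Proposition \ref{decomp}, the profile $rH_j+sH_{j+1}$ is a sum of nodal profiles whose sizes are bounded independently of $N$. Lemma \ref{target} now gives $p_N^D(M)=1$ for all large $N$. \qed

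\section{Examples}

\subsection{Trapezoids}

Take $q=1$ and $\varphi_i\equiv1$ in (\ref{nodal}). Corollary \ref{sum} shows that, for every $d\ge3$, the ball $B(d)$ is fully filled by the convex domain
\[\Big\{\rho_2<1,\ \ \rho_1<\tfrac12(d-1)(d-2)+(3d-2)(1-\rho_2)\Big\}.\]
For $d=3$ its moment image has vertices $(0,0)$, $(8,0)$, $(1,1)$ and $(0,1)$.

The trapezoids $\{\rho_2<1,\ \rho_1<1+\varepsilon(1-\rho_2)\}$ are steep for every $\varepsilon>0$. So packing stability holds, in every target, for shapes arbitrarily close to a cube.

\subsection{Star-shaped domains}

Suppose that $N$ copies of $\lambda D$ embed in $B(1)$. The monotonicity and disjoint union properties of ECH capacities \cite{Hu1} give
\[N\lambda\,c_k(D)\le c_{Nk}(B(1))\le\sqrt{2Nk}.\]
Hence, for all $N,k\ge1$,
\begin{equation}\label{obstruction}
p_N^D(B(1))\le\frac{4k\vol D}{c_k(D)^2}.
\end{equation}

{\it Proof of Proposition \ref{fail}.} Let $T$ be the least action of a closed characteristic on $\partial D$. By \cite[Theorem 2]{ABHS} there are smooth star-shaped domains with $T^2/\vol D$ arbitrarily large. We have $c_1(D)\ge T$, and both $c_1$ and the volume depend continuously on $D$. Now apply (\ref{obstruction}) with $k=1$. \qed

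\medskip

Read in the other direction, (\ref{obstruction}) turns our embeddings into bounds on capacities.

\begin{corollary}
If $D$ is one of the domains in Theorems \ref{stable} and \ref{open}, then $c_k(D)\le2\sqrt{k\vol D}$ for every $k$.
\end{corollary}

\begin{remark}
Hutchings \cite{Hu2} has conjectured this inequality, in strict form, for all dynamically convex domains. Packing stability with respect to every convex domain would imply the weak form for convex domains, and we have not proved it. We also do not decide whether many equal polydisks fully fill a ball. A polydisk is not steep, and our construction needs some slope to account for the term $(3d-2)(q-c)$ in (\ref{nodal}), which comes from the normal bundle of the rational curve.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABHS} A. Abbondandolo, B. Bramham, U. Hryniewicz and P. Salom\~ao, Sharp systolic inequalities for Reeb flows on the three-sphere, Invent. Math. 211 (2018).

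\bibitem{Ba} A. Banyaga, Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique, Comment. Math. Helv. 53 (1978).

\bibitem{Bi1} P. Biran, A stability property of symplectic packing, Invent. Math. 136 (1999).

\bibitem{Bi2} P. Biran, Lagrangian barriers and symplectic embeddings, Geom. Funct. Anal. 11 (2001).

\bibitem{Bo} M. Bottkol, Bifurcation of periodic orbits on manifolds, and Hamiltonian systems, J. Differential Equations 37 (1980).

\bibitem{BH1} O. Buse and R. Hind, Symplectic embeddings of ellipsoids in dimension greater than four, Geom. Topol. 15 (2011).

\bibitem{BH2} O. Buse and R. Hind, Ellipsoid embeddings and symplectic packing stability, Compos. Math. 149 (2013).

\bibitem{BHO} O. Buse, R. Hind and E. Opshtein, Packing stability for symplectic $4$-manifolds, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{CCFHR} K. Choi, D. Cristofaro-Gardiner, D. Frenkel, M. Hutchings and V. Ramos, Symplectic embeddings into four-dimensional concave toric domains, J. Topol. 7 (2014).

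\bibitem{CG} D. Cristofaro-Gardiner, Symplectic embeddings from concave toric domains into convex ones, J. Differential Geom. 112 (2019).

\bibitem{CMM} D. Cristofaro-Gardiner, N. Magill and D. McDuff, Curvy points, the perimeter, and the complexity of convex toric domains, preprint (2025).

\bibitem{Ed} O. Edtmair, Packing stability and the subleading asymptotics of symplectic Weyl laws, arXiv:2509.15390.

\bibitem{EV} M. Entov and M. Verbitsky, Unobstructed symplectic packing for tori and hyperk\"ahler manifolds, J. Topol. Anal. 8 (2016).

\bibitem{Go} R. Gompf, A new construction of symplectic manifolds, Ann. of Math. 142 (1995).

\bibitem{GHR} J. Gutt, M. Hutchings and V. Ramos, Examples around the strong Viterbo conjecture, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{Hu1} M. Hutchings, Quantitative embedded contact homology, J. Differential Geom. 88 (2011).

\bibitem{Hu2} M. Hutchings, ECH capacities and the Ruelle invariant, J. Fixed Point Theory Appl. 24 (2022).

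\bibitem{KT} Y. Karshon and S. Tolman, Centered complexity one Hamiltonian torus actions, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{Ke} A. Kechris, Classical Descriptive Set Theory, Springer, 1995.

\bibitem{Op} E. Opshtein, Singular polarizations and ellipsoid packings, Int. Math. Res. Not. (2013).

\end{thebibliography}

\end{document}
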